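\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ham}{\operatorname{Ham}}

\begin{document}

\title{Symplectic rigidity and flexibility for fractional Sobolev topologies on diffeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the Eliashberg--Gromov theorem, a diffeomorphism that is a uniform limit of symplectomorphisms is symplectic. We ask when uniform convergence can be replaced by convergence in $W^{s,p}$, $0<s<1$, on a closed symplectic manifold of dimension $2n\ge4$. For $p\le2$ we prove that this is possible if and only if $sp\ge1$, so the threshold in the scale $H^s$ is $s=1/2$. When $sp<1$, every measure-preserving $W^{s,p}$ map is a limit of Hamiltonian diffeomorphisms. For large $p$ a second threshold appears: the theorem holds whenever $sp>n$, and $n$ cannot be replaced by any smaller number.
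\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the following question about a closed symplectic manifold $(M,\omega)$ of dimension $2n\ge4$: how strongly must a sequence of symplectomorphisms converge for its limit to preserve $\omega$? We measure convergence in the fractional Sobolev norms $W^{s,p}$, whose definition is recalled in Section~\ref{sec:prelim}. We say that \emph{$W^{s,p}$-rigidity} holds if every smooth diffeomorphism that is a $W^{s,p}$-limit of symplectomorphisms is itself symplectic. This is obvious for $s\ge1$, and the question is what happens for $s<1$.

Two classical results lie at the ends of this range. Eliashberg and Gromov \cite{Eli87,Gro86} proved that symplectomorphisms are $C^0$-closed among diffeomorphisms. Katok \cite{Kat73} showed that Hamiltonian diffeomorphisms can rearrange sets of equal volume at will, up to an error of small measure; see also \cite{Pol17} for $L^p$-approximation by symplectic maps. With the Sobolev embedding, these results give the following.

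\begin{theorem}[\cite{Eli87,Gro86,Kat73}]
$W^{s,p}$-rigidity holds if $sp>2n$, and fails if $s=0$.
\end{theorem}

As far as we know, the transition between these two behaviors has not been located for any $p$. The closest work we know of is on quantitative non-squeezing. In dimension four, Sackel, Song, Varolgunes and Zhu \cite{SSVZ24} proved that a set whose removal lets a ball embed in a thinner cylinder has Minkowski dimension at least $2$, and that this is attained for some radii; see \cite{OS24} for all radii. Following a question of Guth, they also estimated the volume that an $L$-Lipschitz embedding must leave outside the cylinder. Those constructions place the image of a ball in a prescribed set. Here we need symplectomorphisms of the whole manifold that approximate a prescribed map.

Our first result settles the question for $p\le2$.

\begin{theorem}\label{thm:intro1}
For $1\le p\le2$, $W^{s,p}$-rigidity holds if and only if $sp\ge1$. For every $p$, if $sp<1$ then all measure-preserving maps of class $W^{s,p}$ are $W^{s,p}$-limits of Hamiltonian diffeomorphisms.
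\end{theorem}

\begin{corollary}
Symplectomorphisms are $H^s$-closed among diffeomorphisms if and only if $s\ge1/2$.
\end{corollary}

For large $p$ the critical value of $sp$ is neither $1$ nor the Sobolev value $2n$.

\begin{theorem}\label{thm:intro2}
$W^{s,p}$-rigidity holds whenever $sp>n$. For every $\kappa\in(0,n)$, it fails when $sp=\kappa$ and $p$ is large enough.
\end{theorem}

The full statement is Theorem~\ref{thm:main}. Here is the reason for the two thresholds. The $W^{s,p}$-norm controls a map uniformly on almost every submanifold of dimension less than $sp$. On the other hand, it hardly sees a bounded error of slope $1/\delta$ in the $\delta$-neighborhood of a set of codimension greater than $sp$. For $sp>n$ we therefore control Lagrangian tori, which are $C^0$-rigid \cite{LS94}. The other source of rigidity is softer: the Poisson bracket is continuous on $H^{1/2}$.

Most of the work is in the two flexible constructions. For $sp<1$ we may cut along hypersurfaces, but the cuts must be smoothed symplectically with slope $O(1/\delta)$. Cutting off a Hamiltonian, as in Katok's argument, gives no such bound. We start instead from the point reflection of a round ball, for which the bound is evident, and generate permutations of cubes from it. For $1<sp<n$ cuts along hypersurfaces are too expensive. We then allow errors of small amplitude everywhere, and confine the large errors to thin neighborhoods of sets of codimension $n$.

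We do not determine the threshold for a fixed $p>2$. If $s_*(p)$ is the supremum of the $s$ for which rigidity fails, our results say that
\[
s_*(p)=\frac1p\quad(p\le2),\qquad
\frac1p\le s_*(p)\le\min\Big\{\frac12,\frac np\Big\}\quad(p>2),\qquad
\lim_{p\to\infty}p\,s_*(p)=n .
\]

\section{Preliminaries and main result}\label{sec:prelim}

Throughout, $(M,\omega)$ is closed and connected, of dimension $d=2n\ge4$, and $\mu=\omega^n/n!$. We fix an embedding $M\subset\R^\nu$, and regard maps into $M$ as $\R^\nu$-valued functions. A measurable map $f:M\to M$ is \emph{measure-preserving} if $f_*\mu=\mu$; it need not be invertible. The Hamiltonian flow of $H$ is denoted by $\phi_H^t$, and $[f,g]=fgf^{-1}g^{-1}$.

\begin{definition}
For $0<s<1$, $1\le p<\infty$ and $E\subset M$, let
\[
[u]_E^p=\int_E\int_E\frac{|u(x)-u(y)|^p}{|x-y|^{d+sp}}\,d\mu(x)\,d\mu(y),
\qquad \|u\|_{s,p}^p=\|u\|_{L^p}^p+[u]_M^p .
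\]
\end{definition}

The resulting topology does not depend on the embedding. We always write $\kappa=sp$. The symbol $\lesssim$ denotes inequality up to a constant that is independent of the parameters of the construction at hand. We use the following standard facts.

\begin{lemma}\label{lem:tools}
\begin{enumerate}
\item If $F$ is Lipschitz and $u_j\to u$ in $W^{s,p}$, then $F\circ u_j\to F\circ u$ in $W^{s,p}$.
\item If $\kappa<1$, a sequence that is bounded in $BV\cap L^\infty$ and converges in $L^1$ also converges in $W^{s,p}$.
\item If $\kappa<1$, multiplication by the indicator of a smooth domain or a coordinate cube is bounded on $W^{s,p}$. For cubes $Q$ of side $\e$ in a fixed compact part of a chart,
\begin{equation}\label{eq:cube}
[u\ind_Q]_M^p\lesssim [u]_Q^p+\e^{-\kappa}\|u\|_{L^p(Q)}^p .
\end{equation}
\item If $\kappa>1$, then
\begin{equation}\label{eq:GN}
\|u\|_{s,p}^p\lesssim\|u\|_{L^\infty}^{p-\kappa}\|u\|_{W^{1,\kappa}}^\kappa .
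\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows from dominated convergence along subsequences. For part 2, work in charts and integrate the bound
\[
\|u(\cdot+h)-u\|_{L^p}^p\lesssim\|u\|_{L^\infty}^{p-1}\min\{\|u\|_{L^1},|h|\,\|u\|_{BV}\}
\]
against $|h|^{-d-\kappa}$. The indicator of a half-space is a multiplier of $W^{s,p}(\R^d)$ when $sp<1$ \cite[Section~2.8.7]{Tri83}. This gives the first claim of part 3, and \eqref{eq:cube} follows by extension from the unit cube and scaling. Part 4 is the fractional Gagliardo--Nirenberg inequality \cite{BM01}.
\end{proof}

We can now state our results in full.

\begin{theorem}\label{thm:main}
Let $0<s<1$ and $1\le p<\infty$.
\begin{enumerate}
\item If $sp<1$, the closure of $\Ham(M,\omega)$ in $W^{s,p}$ is the set of all measure-preserving maps $M\to M$ of class $W^{s,p}$. In particular, $W^{s,p}$-rigidity fails.
\item For every $\kappa_0<n$ there is $p_0=p_0(n,\kappa_0)$ such that $W^{s,p}$-rigidity fails if $p\ge p_0$ and $sp\le\kappa_0$.
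\item $W^{s,p}$-rigidity holds in each of the following cases:
\[
\text{\rm(a) } p\le2,\ sp\ge1;\qquad \text{\rm(b) } p>2,\ s>1/2;\qquad \text{\rm(c) } sp>n .
\]
\end{enumerate}
\end{theorem}

The last sentence of part 1 uses a volume-preserving diffeomorphism that is not symplectic; one is given by \eqref{eq:target} below. We prove part 3 here. Let $\psi_j$ be symplectomorphisms that converge in $W^{s,p}$ to a diffeomorphism $\psi$.

\paragraph{Rigidity from half a derivative}
In cases (a) and (b) we have $\psi_j\to\psi$ in $H^{1/2}$. In case (a) this follows by comparing the integrands, since the maps are bounded. In case (b) it follows from H\"older's inequality. For $f,g,\zeta\in C^\infty(M)$, integration by parts gives
\[
\int_M\zeta\,\{f,g\}\circ\psi_j\,d\mu
=\int_M\zeta\,\{f\circ\psi_j,g\circ\psi_j\}\,d\mu
=\int_M(f\circ\psi_j)\,\{g\circ\psi_j,\zeta\}\,d\mu .
\]
The first order operator $\{\cdot,\zeta\}$ is bounded from $H^{1/2}$ to $H^{-1/2}$. By Lemma~\ref{lem:tools}(1) we may pass to the limit at both ends, and we obtain $\{f,g\}\circ\psi=\{f\circ\psi,g\circ\psi\}$. Thus $\psi$ is symplectic. Poisson brackets are used in a similar way for the $C^0$ theorem in \cite{CV08,Hum09}, where the passage to the limit is much deeper.

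\paragraph{Rigidity from Lagrangian tori}
Case (c) rests on a theorem of Laudenbach and Sikorav \cite{LS94}: \emph{if Lagrangian embeddings of a closed $n$-manifold in $\R^{2n}$ converge uniformly to a smooth embedding, then the limit is Lagrangian.} Its use in proving $C^0$-rigidity is explained in \cite{Mul16}. We combine it with a trace estimate.

\begin{lemma}\label{lem:trace}
Let $sp>n$. Let $T\subset\R^D$ be a compact set that can be covered by $O(2^{in})$ balls of radius $2^{-i}$, for every $i\ge0$. Then, for $u\in C_c^\infty(\R^D)$,
\[
\int_{\R^D}\sup_{T+v}|u|^p\,dv\lesssim\|u\|_{W^{s,p}(\R^D)}^p .
\]
\end{lemma}

\begin{proof}
Let $u_i(x)$ be the mean of $u$ on $B(x,2^{-i})$. If $|x-x'|\le2^{-i}$, then
\[
|u_{i+1}(x)-u_i(x)|^p\lesssim2^{2iD}\iint_{B(x',2^{1-i})^2}|u(y)-u(y')|^p\,dy\,dy' .
\]
The integral of the right-hand side over $x'$ is $\lesssim2^{-isp}\|u\|_{W^{s,p}}^p$. Summing over the covering, we see that $v\mapsto\sup_{T+v}|u_{i+1}-u_i|$ has $L^p$-norm $\lesssim2^{i(n-sp)/p}\|u\|_{W^{s,p}}$. This is summable in $i$, and the term $u_0$ is controlled by $\|u\|_{L^p}$.
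\end{proof}

Fix $x\in M$ and Darboux charts around $x$ and $\psi(x)$. Every Lagrangian plane at $x$ is tangent to a small Lagrangian torus $T$. Apply Lemma~\ref{lem:trace} to a cutoff of $\psi_j-\psi$. A subsequence then converges uniformly on $T+v$ for almost every small $v$. Hence $\psi(T+v)$ is Lagrangian for these $v$, and by continuity also for $v=0$. Thus $\psi^*\omega$ vanishes on all Lagrangian planes, which means that $\psi^*\omega=c\,\omega$ for a function $c$. Since $dc\wedge\omega=0$ and $n\ge2$, $c$ is constant.

To see that $c=1$, take a smooth map $\sigma$ from a closed oriented surface to $M$ with $\int\sigma^*\omega\ne0$. Let $\Pi$ be the projection of a tubular neighborhood of $M\subset\R^\nu$ onto $M$. Since $2\le n$, Lemma~\ref{lem:trace} applies to the image of $\sigma$ and to a cutoff of $(\psi_j-\psi)\circ\Pi$. It gives a small $v$ such that, with $\sigma_v=\Pi\circ(\sigma+v)$, a subsequence of $\psi_j\circ\sigma_v$ converges uniformly to $\psi\circ\sigma_v$. These maps are eventually homotopic, so $c\int\sigma^*\omega=\int\sigma^*\omega$. This proves part 3.

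\paragraph{The strategy for proving flexibility}
Part 1 is proved in Section~\ref{sec:small}, by showing that the closure of $\Ham(M,\omega)$ contains enough discontinuous maps. For part 2 a single non-symplectic limit, supported in a Darboux chart, is enough. It is constructed in Section~\ref{sec:large}. The two sections are independent of each other.

\section{The construction for $sp<1$}\label{sec:small}

Let $\kappa<1$, and denote by $\Cl$ the $W^{s,p}$-closure of $\Ham(M,\omega)$. Its elements are measure-preserving, because this property survives almost everywhere convergence. Part 1 of Theorem~\ref{thm:main} therefore reduces to the following.

\begin{theorem}\label{thm:small}
Every measure-preserving $f\in W^{s,p}(M;M)$ belongs to $\Cl$.
\end{theorem}

The proof has three steps.
\begin{enumerate}
\item The point reflection of a ball, extended by the identity, is in $\Cl$. By composing two conjugates of it, we reflect the symmetric difference of two symplectic balls.
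\item This symmetric difference can be made to converge to a union of four cubes. Only the shapes of the balls enter the estimate, and not the derivatives of the conjugating map. We deduce that $\Cl$ contains the even permutations of the cubes of a fine grid.
\item We approximate $f$ by such a permutation. For approximation in measure or in $L^p$, this step goes back to \cite{Lax71,BG03}.
\end{enumerate}

\subsection{Step I: Reflecting a ball}

Call $\sigma\in\Cl$ \emph{admissible} if $u\mapsto u\circ\sigma$ is bounded on $W^{s,p}$. Hamiltonian diffeomorphisms are admissible.

\begin{lemma}\label{lem:compose}
If $f\in\Cl$ and $\sigma$ is admissible, then $f\circ\sigma\in\Cl$.
\end{lemma}

\begin{proof}
Let $f_i\to f$ and $\sigma_j\to\sigma$, with $f_i,\sigma_j$ Hamiltonian. By Lemma~\ref{lem:tools}(1), $f_i\circ\sigma_j\to f_i\circ\sigma$ as $j\to\infty$. By admissibility, $f_i\circ\sigma\to f\circ\sigma$.
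\end{proof}

Fix a Darboux chart identified with a ball around $0\in\mathbb{C}^n$, and a smaller ball $B=\{|z|<\rho\}$. For a set $E=-E$ compactly contained in the chart, let $R_E$ be the map $z\mapsto-z$ on $E$ and the identity elsewhere.

\begin{lemma}\label{lem:reflect}
Let $g=\phi_H^1$, where $H$ is even and compactly supported in the chart. Then $R_{B\triangle g(B)}\in\Cl$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The map
\[
z\mapsto\exp\Big(i\pi\chi\Big(\frac{|z|-\rho}{\delta}\Big)\Big)z
\]
is generated by a compactly supported radial Hamiltonian. It equals $R_B$ outside a shell of volume $O(\delta)$, and its derivative on the shell is $O(1/\delta)$. Lemma~\ref{lem:tools}(2) gives $R_B\in\Cl$, and $R_B$ is admissible by Lemma~\ref{lem:tools}(3).

Since $g$ is odd, $gR_Bg^{-1}=R_{g(B)}$. Hence $R_{B\triangle g(B)}=gR_Bg^{-1}R_B$, and Lemma~\ref{lem:compose} applies.
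\end{proof}

\subsection{Step II: Exchanging cubes}

Take a smooth triangulation of $M$ in which each top-dimensional simplex lies in a Darboux chart, and fix one such chart for each simplex. For small $\e$, let $\Q$ consist of those cubes of the $\e$-grids of these charts that lie in the interior of the corresponding simplex. The uncovered set $Y$ satisfies
\begin{equation}\label{eq:Y}
\mu(Y)\lesssim\e,\qquad\|\ind_Y\|_{BV}\lesssim1 .
\end{equation}
Indeed, $Y$ lies within $O(\e)$ of the faces of the triangulation, and its boundary consists of $O(\e^{1-d})$ faces of cubes.

For a permutation $\pi$ of $\Q$, let $P_\pi$ map each $Q$ onto $\pi(Q)$ by a translation in the coordinates, and let $P_\pi=\id$ on $Y$.

\begin{proposition}\label{pn:perm}
If $\e$ is small enough, then $P_\pi\in\Cl$ for every even $\pi$.
\end{proposition}

\begin{proof}
We first produce one double transposition. Near a point of $\partial B$, choose Darboux coordinates $(x_1,y_1,z')$ in which $B=\{y_1<0\}$, on a neighborhood $O$ with $O\cap(-O)=\emptyset$. Fix a small $c>0$, and let $\e\ll c$. Let $\alpha'(x_1)$ and $\beta(z')$ be mollifications of
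\[
\e\big(\ind_{[0,\e]}-\ind_{[c,c+\e]}\big)\qquad\text{and}\qquad\ind_{[0,\e]^{d-2}} .
\]
As $\int\alpha'=0$, it has a compactly supported primitive $\alpha$. Let $H=-\alpha(x_1)\beta(z')$ for $|y_1|\le2\e$. Cut it off in $y_1$ inside $O$, and extend it to an even function.

Along a trajectory starting on $\{y_1=0\}$, the quantities $x_1$ and $\beta(z')$ are conserved up to time $1$, and $\dot y_1=\alpha'\beta$. So $g=\phi_H^1$ maps $\{y_1=0\}$ onto the graph $\{y_1=\alpha'(x_1)\beta(z')\}$. Up to a null set, $B\triangle g(B)=D\cup(-D)$, where $D$ is the region between this graph and the hyperplane.

As the mollification parameter tends to zero, $D$ has bounded perimeter and converges in measure to the union of two coordinate cubes $Q_1,Q_2$ of side $\e$. By Lemmas~\ref{lem:reflect} and \ref{lem:tools}(2), $\Cl$ contains the involution that exchanges $Q_1$ with $-Q_1$ and $Q_2$ with $-Q_2$. Give $-O$ the reflected chart. Then these exchanges are translations in the coordinates, and the four cubes lie within $O(\e)$ of four fixed distinct points.

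Next we move this involution around. The group $\Ham(M,\omega)$ acts transitively on quadruples of germs of Darboux charts at distinct points. Indeed, it acts transitively on the quadruples of points. A symplectic germ fixing a point is joined to the identity through such germs, by rescaling and the connectedness of $\mathrm{Sp}(2n)$, and the generating Hamiltonian can be cut off. Small translations in a chart are also realized by cut-off Hamiltonians.

Consequently, any four distinct points with given charts have neighborhoods with the following property: for small $\e$, four coordinate $\e$-cubes, one in each neighborhood, are carried onto $Q_1,-Q_1,Q_2,-Q_2$ by a Hamiltonian diffeomorphism that is a translation on each cube. By compactness, for each $r>0$ and all small $\e$, $\Cl$ contains every double transposition of four cubes of $\Q$ at mutual distance at least $r$. These maps are admissible by Lemma~\ref{lem:tools}(3).

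Fix $r$ so small that six balls of radius $3r$ never cover $M$. Given any four cubes $a,b,a',b'\in\Q$, we can choose cubes $e_1,e_2,e_3$ at distance at least $r$ from them and from each other. With $\sigma_a=(a\,e_1)(e_2\,e_3)$, and similarly for the other cubes,
\[
(a\,b)(a'\,b')=\sigma_a\sigma_b\sigma_a\,\sigma_{a'}\sigma_{b'}\sigma_{a'} .
\]
Double transpositions generate the alternating group, so Lemma~\ref{lem:compose} completes the proof.
\end{proof}

\subsection{Step III: Choosing the permutation}

Let $f$ be as in Theorem~\ref{thm:small}. By absolute continuity of the integral, $\sum_Q[f]_Q^p=o(1)$ as $\e\to0$.

\begin{lemma}\label{lem:birkhoff}
There is an even permutation $\pi$ with $\|f-P_\pi\|_{L^p}^p=o(\e^\kappa)$.
\end{lemma}

\begin{proof}
Let $f_Q\in\R^\nu$ be the mean of $f$ on $Q$, and let $x_Q$ be the center of $Q$. By Jensen's inequality,
\begin{equation}\label{eq:poincare}
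\sum_Q\int_Q|f-f_Q|^p\,d\mu\lesssim\e^\kappa\sum_Q[f]_Q^p=o(\e^\kappa).
\end{equation}
Since $f$ preserves $\mu$, the matrix $\e^{-d}\mu(Q\cap f^{-1}(Q'))$ has row and column sums at most $1$. It can be completed to a doubly stochastic matrix $(m_{QQ'})$ by adding nonnegative entries of total size at most $\e^{-d}\mu(Y)$. From \eqref{eq:Y} and \eqref{eq:poincare},
\[
\e^d\sum_{Q,Q'}m_{QQ'}|f_Q-x_{Q'}|^p\lesssim o(\e^\kappa)+\e^p+\e=o(\e^\kappa).
\]
By Birkhoff's theorem, $(m_{QQ'})$ is a convex combination of permutation matrices. Hence some $\pi$ satisfies $\e^d\sum_Q|f_Q-x_{\pi(Q)}|^p=o(\e^\kappa)$. Changing $\pi$ by one transposition changes this sum by $O(\e^d)$, so we may take $\pi$ even. Using \eqref{eq:Y} and \eqref{eq:poincare} once more gives the claim.
\end{proof}

We now finish the proof of Theorem~\ref{thm:small}. Let $u=f-P_\pi$. The cubes and $Y$ partition $M$, so
\[
[u]_M^p\le2^{p-1}\Big(\sum_Q[u\ind_Q]_M^p+[u\ind_Y]_M^p\Big).
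\]
The map $P_\pi$ is uniformly Lipschitz on each cube, so $\sum_Q[P_\pi]_Q^p\lesssim\e^{p-\kappa}$. By \eqref{eq:cube} and Lemma~\ref{lem:birkhoff},
\[
\sum_Q[u\ind_Q]_M^p\lesssim\sum_Q[f]_Q^p+\e^{p-\kappa}+\e^{-\kappa}\|u\|_{L^p}^p=o(1).
\]
On $Y$, $u$ equals the fixed bounded function $w=f-\id$. Therefore
\[
[u\ind_Y]_M^p\lesssim\int_Y\int_M\frac{|w(x)-w(y)|^p}{|x-y|^{d+\kappa}}\,d\mu\,d\mu+[\ind_Y]_M^p=o(1),
\]
by \eqref{eq:Y} and Lemma~\ref{lem:tools}(2). Thus $P_\pi\to f$ in $W^{s,p}$, and $f\in\Cl$ by Proposition~\ref{pn:perm}. \qed

\section{The construction for $sp<n$ and large $p$}\label{sec:large}

Write $m=n-1$. We use coordinates $(\theta,t,z)$ on $\R^{2n}$, with $z=(x,y)\in\R^m\times\R^m$. We also group them as $\xi=(\theta,x)$ and $\eta=(t,y)$, so that $\omega=\sum d\xi_i\wedge d\eta_i$ and Hamilton's equations are $\dot\xi=\partial_\eta H$, $\dot\eta=-\partial_\xi H$. Norms of functions that are $1$-periodic in $\theta$ are taken on $(\R/\Z)\times\R^{2n-1}$.

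Let $a\in C_c^\infty(\R^{2m})$ and $\tau\in C_c^\infty(\R)$ be nonzero, with $|a|,|\tau'|\le1$, and set
\begin{equation}\label{eq:target}
\Phi(\theta,t,z)=(\theta+\tau'(t)a(z),\,t,\,z).
\end{equation}
This map preserves volume. It is not symplectic, since $\Phi^*\omega=\omega+\tau'\,da\wedge dt$.

\begin{theorem}\label{thm:large}
Let $1<\kappa<n$. If $p\ge p_0(n,\kappa)$ and $s=\kappa/p$, there are symplectomorphisms $\Psi_\e$ of $\R^{2n}$ with $\|\Psi_\e-\Phi\|_{s,p}\to0$ as $\e\to0$. They commute with $\theta\mapsto\theta+1$, and are supported in an $O(\e)$-neighborhood of $\R\times\supp\tau\times\supp a$.
\end{theorem}

For small $c$, polar coordinates embed $(\R/\Z)\times(0,c)\times\{|z|<c\}$ symplectically in $M$. Choose the supports of $\tau$ and $a$ accordingly, and extend all the maps by the identity. By Lemma~\ref{lem:tools}(1), the convergence persists on $M$. It also persists when $s$ is decreased. So Theorem~\ref{thm:large} implies part 2 of Theorem~\ref{thm:main}.

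The symplectomorphism generated by $\tau(t)a(z)$ has the same $\theta$-component as $\Phi$, but it also moves $z$ by $\phi_a^{\tau(t)}$. Our aim is to undo this motion at short intervals of $t$, without disturbing $\theta$.

A \emph{transition to $w$ on $[t_0,t_1]$} is a symplectomorphism $K$ that equals $\id$ near $\{t\le t_0\}$, and equals $\id\times w:(\theta,t,z)\mapsto(\theta,t,w(z))$ near $\{t\ge t_1\}$. It preserves the slab $\{t_0\le t\le t_1\}$. Its \emph{drift} is the function $\theta\circ K-\theta$. For example, if $c_t$ is an isotopy from $\id$ to $w$, stationary near its ends and generated by $H_t$, then the suspension
\begin{equation}\label{eq:susp}
(\theta,t,z)\mapsto\big(\theta+H_t(c_t(z)),\,t,\,c_t(z)\big)
\end{equation}
is a transition to $w$. The proof is organized as follows.
\begin{enumerate}
\item In Section~\ref{sec:saw} we construct a shear that barely changes $\theta$, and moves $\eta$ a definite distance except near a set of codimension $n$.
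\item In Section~\ref{sec:holes} we open holes in the support of a map $\id\times g$. The shear pushes a slab off the remaining support, apart from the same exceptional set.
\item In Section~\ref{sec:trans} we deduce that a commutator has transitions whose drift is the sum of a uniformly small function and a function that is small in $W^{1,\kappa}$.
\item In Section~\ref{sec:assemble} we place these transitions in many small cells and thin slabs.
\end{enumerate}
Making a commutator cheap by displacing a support is an idea from Hofer geometry \cite{EP93}. In \cite{JM19}, large motions on thin sets, with errors controlled by interpolation, are used to bound geodesic distances on diffeomorphism groups. The averaging over translations in Section~\ref{sec:trans} is that of Federer and Fleming \cite{FF60}.

\subsection{Step I: A sawtooth shear}\label{sec:saw}

Let $k$ be a large integer and let $0<\delta\ll1/k$. Denote by $r(\xi)$ the distance from $\xi$ to $(2k)^{-1}\Z^n$. We regard $r$ also as a function on $\R^{2n}$. Let $I_+=[-0.1,0.6]$ and $I_-=[0.4,1.1]$.

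\begin{lemma}\label{lem:saw}
There are a constant $c_0=c_0(n)$ and a function $\Lambda\in C^\infty(\R^n)$, $1/k$-periodic in each variable, such that
\begin{equation}\label{eq:saw}
|\Lambda|\lesssim k^{-1},\qquad|\nabla\Lambda|\le c_0,\qquad|D^2\Lambda|\lesssim(r+\delta)^{-1},\qquad|D^3\Lambda|\lesssim(r+\delta)^{-2}.
\end{equation}
Moreover, wherever $r\ge\delta$, either $|\partial_x\Lambda|>2$, or else for one choice of sign $\pm\partial_\theta\Lambda\ge3$ and $k\theta\in I_\pm+\Z$.
\end{lemma}

\begin{proof}
Let $q$ be a smooth $1$-periodic function with $q'>0$ on $(0,\frac12)$ and $q'<0$ on $(\frac12,1)$, which is quadratic near $0$ and near $\frac12$. The critical set of $\sum_iq(\xi_i)$ is $\frac12\Z^n$. In the ball of radius $0.1$ about each critical point $c$, precompose this function with a radial homeomorphism. Take it to be a diffeomorphism away from $c$, the identity near the boundary, and $c+\xi\mapsto c+\xi/|\xi|^{1/2}$ near $c$. Call the resulting periodic function $\Lambda_0$.

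The gradient of $\Lambda_0$ does not vanish outside $\frac12\Z^n$, and $\Lambda_0(c+\xi)-\Lambda_0(c)$ is homogeneous of degree one for small $\xi$. So $|\nabla\Lambda_0|$ is bounded above and below. After multiplying by a constant, we have $|\nabla\Lambda_0|\ge4$. Hence $|\partial_x\Lambda_0|>2$ or $|\partial_\theta\Lambda_0|\ge3$. Outside the balls, $\partial_\theta\Lambda_0$ has the sign of $q'(\theta)$. Inside them, $\theta$ lies in both $I_++\Z$ and $I_-+\Z$.

Now take $k^{-1}\Lambda_0(k\xi)$. Near each lattice point, multiply its homogeneous part by a cutoff in $r/\delta$ that vanishes for $r\le\delta/2$ and equals $1$ for $r\ge\delta$. The bounds \eqref{eq:saw} follow from homogeneity.
\end{proof}

Let $\chi\in C_c^\infty(\R;[0,1])$ satisfy $|\chi'|\le1/(2c_0)$, and let it equal $1$ on a long interval, to be fixed in Section~\ref{sec:trans}. The generating function $\xi\cdot\eta'-\chi(t')\Lambda(\xi)$ defines a symplectic map $h(\xi,\eta)=(\xi',\eta')$ by
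\begin{equation}\label{eq:h}
\eta'=\eta+\chi(t')\nabla\Lambda(\xi),\qquad\theta'=\theta-\chi'(t')\Lambda(\xi),\qquad x'=x .
\end{equation}
Since $|\chi'\partial_\theta\Lambda|\le\frac12$, these equations can be solved uniquely in both directions. Thus $h$ is a diffeomorphism, and $|Dh^{\pm1}|\lesssim1/\delta$. It changes $\theta$ by $O(1/k)$, and it is the identity for large $|t|$. Where $\chi=1$, it is the shear $(\xi,\eta)\mapsto(\xi,\eta+\nabla\Lambda(\xi))$.

\subsection{Step II: Opening holes}\label{sec:holes}

In the cylinder $(\R/\Z)\times\R$, the rectangles $I_+\times[2,c_0+1]$ and $I_-\times[-c_0-1,-2]$ lie in the interiors of two disjoint embedded discs. Identify each disc with a round disc by an area-preserving map. Let $\gamma_0$ be a smooth function that is radial in each disc, vanishes near the rectangles, and equals $1$ near the complement of the discs. Its flow rotates concentric circles, so the derivative of the flow grows at most linearly in time.

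Set $\gamma(\theta,t)=\gamma_0(k\theta,t)$. Let $L\in C_c^\infty(\{|z|<1\})$ and $|\beta|\le1$. The time-one map of $\beta\gamma L$ is
\[
G(\theta,t,z)=\Big(\phi_\gamma^{\beta L(z)}(\theta,t),\ \phi_L^{\beta\gamma(\theta,t)}(z)\Big).
\]
In the variables $(k\theta,t)$, the flow of $\gamma$ is that of $\gamma_0$ run $k$ times faster. Hence $|DG|\lesssim k^2$. The map $G$ changes $\theta$ by $O(1/k)$, and moves points a bounded distance. It equals $\id\times\phi_L^\beta$ for large $|t|$. It is the identity outside the closed set
\[
S=\{(\theta,t)\in\supp\gamma,\ |z|\le1\},
\]
and so $G(S)=S$.

Let $Z=\{|t|\le1,\ |z|\le1\}$. For $v\in\R^n$, write $w+v$ for the translate of $w\in\R^{2n}$ in the $\xi$ variables. There is $c>0$ such that
\begin{equation}\label{eq:displace}
w\in Z,\quad r(w)\ge\delta,\quad|v|\le c/k\qquad\Longrightarrow\qquad h(w)-v\notin S .
\end{equation}
Indeed, in the first alternative of Lemma~\ref{lem:saw} the point $h(w)$ has $|y|>1$. In the second, its coordinates $(k\theta,t)$ lie in one of the two rectangles.

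\subsection{Step III: A transition with small drift}\label{sec:trans}

\begin{proposition}\label{pn:trans}
Let $1<\kappa<n$ and $A,L\in C_c^\infty(\R^{2m})$. There are $R\in\mathbb{N}$ and $C$ with the following property. For all large $k$ and all $\alpha,\beta\in[-1,1]$, there is a transition $K$ to $[\phi_A^\alpha,\phi_L^\beta]$ on $[-R,R]$, which is the identity for $|z|\ge R$ and commutes with $\theta\mapsto\theta+1/k$. Its drift is a sum $u'+u''$ of smooth functions, $1/k$-periodic in $\theta$ and supported in $\{|t|,|z|<R\}$, and
\begin{equation}\label{eq:trans}
|u'|\lesssim k^{-1},\qquad|u''|\lesssim1,\qquad\|u''\|_{W^{1,\kappa}}\lesssim k^{-1},\qquad|DK|+|\nabla u'|\lesssim k^C .
\end{equation}
\end{proposition}

\begin{proof}
After conjugating by a dilation $(\theta,t,z)\mapsto(\theta,c^2t,cz)$, we may assume that $A$ and $L$ are supported in the open unit ball. Write $f=\phi_A^\alpha$ and $g=\phi_L^\beta$.

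Let $\delta\ll\lambda\ll1/k$. For $|v|<\lambda$, let $T_v$ be the time-one map of $\chi_0(t,z)\,v\cdot\eta$, where $\chi_0$ is a compactly supported cutoff. Well inside $\{\chi_0=1\}$ we have $T_v(w)=w+v$. For large $k$, the maps $h$, $G$ and $T_v$ move points by at most a constant $C_0$, which does not depend on $\chi$ or $\chi_0$. We fix both cutoffs to equal $1$ on the $(4C_0+2)$-neighborhood $\Omega$ of $Z$. Define
\[
\tilde G=h^{-1}\circ T_v\circ G\circ h .
\]
This map changes $\theta$ by $O(1/k)$. It equals $\id\times g$ for large $|t|$, and is the identity for large $|z|$, uniformly in the parameters.

Let $\rho(t)$ be smooth, equal to $0$ for $t\le-1$ and to $1$ for $t\ge1$. Let $F$ be the time-one map of $\alpha\rho(t)A(z)$. It is a transition to $f$, and its drift $U=\alpha\rho'(t)A(z)$ is supported in $Z$. Set
\[
K=F\circ\tilde G\circ F^{-1}\circ(\id\times g^{-1}).
\]
For a fixed large $R$, this is a transition to $[f,g]$ with the required support and periodicity. Its drift is
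\[
\big((\theta\circ\tilde G-\theta)+u\big)\circ F^{-1}\circ(\id\times g^{-1}),\qquad u:=U\circ\tilde G-U .
\]
The two summands define $u'$ and $u''$, and the first two bounds in \eqref{eq:trans} hold. The maps $F^{-1}$ and $g^{-1}$ preserve volume and have bounded derivatives. So for the third bound it suffices to estimate $u$.

The function $|u|+|\nabla u|$ vanishes at $w$ unless $w\in Z$ or $\tilde G(w)\in Z$. For such $w$, all the points that occur in the composition $\tilde G(w)$ lie well inside $\Omega$. There $h$ is a shear and $T_v$ is a translation. We consider two cases.

\emph{Case 1: $h(w)\notin S$.} Near $w$ we have
\[
\tilde G(\xi,\eta)=(\xi+v,\ \eta+\Delta(\xi)),\qquad\Delta(\xi)=\nabla\Lambda(\xi)-\nabla\Lambda(\xi+v),
\]
so $|u|+|\nabla u|\lesssim\lambda+|\Delta|+|D\Delta|$. By \eqref{eq:saw}, this is $\lesssim\lambda^{1/3}$ where $r\ge\lambda^{1/3}$. Everywhere, it is $\lesssim r(\xi)^{-1}+r(\xi+v)^{-1}$. One period of $\Omega$ involves $O(k^n)$ lattice points, and $\kappa<n$. Hence this case contributes to $\|u\|_{W^{1,\kappa}}^\kappa$ at most a constant times
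\begin{equation}\label{eq:case1}
\lambda^{\kappa/3}+k^n\lambda^{(n-\kappa)/3}.
\end{equation}

\emph{Case 2: $h(w)\in S$.} Let $r_0=r(w)$ and $r_1=r(G(h(w))+v)$, so that $r_1=r(\tilde G(w))$. If $w\in Z$, then $r_0<\delta$ by \eqref{eq:displace}. If $\tilde G(w)\in Z$, then $r_1<\delta$, again by \eqref{eq:displace}, because $h(\tilde G(w))-v=G(h(w))\in S$. The chain rule gives
\[
|u(w)|+|\nabla u(w)|\lesssim\frac{k^2}{r_0r_1}\big(\ind_{r_0<\delta}+\ind_{r_1<\delta}\big).
\]
The point $G(h(w))$ does not depend on $v$. Therefore, for each $w$,
\[
\int_{|v|<\lambda}r_1^{-\kappa}\,dv\lesssim1,\qquad\int_{|v|<\lambda}r_1^{-\kappa}\ind_{r_1<\delta}\,dv\lesssim\delta^{n-\kappa}.
\]
The corresponding integrals of $r_0^{-\kappa}$ over one period of $\Omega$ are $\lesssim k^n$ and $\lesssim k^n\delta^{n-\kappa}$. By Fubini's theorem, there is a $v$ for which this case contributes at most a constant times
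\begin{equation}\label{eq:case2}
k^{n+2\kappa}\lambda^{-n}\delta^{n-\kappa}.
\end{equation}

Take $\lambda=k^{-C_1}$ with $C_1$ so large that \eqref{eq:case1} is at most $k^{-\kappa}$. Then take $\delta=k^{-C_2}$ with $C_2$ so large that the same holds for \eqref{eq:case2}. This gives the third bound in \eqref{eq:trans}. The last follows from $|D\tilde G|\lesssim k^2\delta^{-2}$.
\end{proof}

\subsection{Step IV: Assembling the transitions}\label{sec:assemble}

We work first at unit scale, with $a$ replaced by $a(\e z)$ and $\tau$ by $\hat\tau(t)=\e^{-2}\tau(\e^2t)$. Local commutators can only produce Hamiltonians with zero local mean, so we begin by splitting off the mean.

Choose $\zeta\in C_c^\infty(\R^{2m})$ with $\sum_{i\in\Z^{2m}}\zeta(\cdot-i)=1$. Choose a smooth radial $\zeta_0$, supported in $\{|z|<1/3\}$, with $\int\zeta_0=\int\zeta=1$. Let
\[
H_0=\sum_ia(\e i)\,\zeta_0(\cdot-i),\qquad H=\sum_ia(\e i)\,(\zeta-\zeta_0)(\cdot-i).
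\]
Here and below, $i$ ranges over the $O(\e^{-2m})$ lattice points with $a(\e i)\ne0$. All derivatives of $H_0$ and $H$ are bounded uniformly in $\e$, and
\begin{equation}\label{eq:split}
H_0(z)+H(z)=a(\e z)+O(\e).
\end{equation}
The function $\zeta_0-\zeta$ has mean zero, so it is the divergence of a compactly supported vector field $(A_1,\dots,A_{2m})$. Thus
\[
\zeta_0-\zeta=\sum_l\{A_l,L_l\},
\]
where $L_l\in C_c^\infty$ is linear near $\supp A_l$. We fix the sign of the bracket by requiring that $[\phi_A^\sigma,\phi_L^\sigma]=\phi_{\{A,L\}}^{\sigma^2}+O(\sigma^3)$.

From now on, the exponents denoted by $C$ depend only on $n$ and $\kappa$.

\begin{lemma}\label{lem:slab}
There is $\ell\in\mathbb{N}$ with the following property. Let $j\in\mathbb{N}$, let $N=\ell j^2$, and let $k$ be a large multiple of $N$. For each $b\in[-1,1]$ there is a transition to $\phi_H^{-b/j^2}$ on $[0,j^{-2}]$ that commutes with $\theta\mapsto\theta+1$. It moves $z$ a bounded distance, it is the identity when $z$ is farther than a fixed distance from the points $i$, and its derivative is $\lesssim k^C$. Its drift is a sum $u_1+u_2+u_3$ of smooth $1$-periodic functions supported inside the slab, with
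\begin{gather*}
|u_1|\lesssim N/k,\qquad|\nabla u_1|\lesssim k^C;\qquad\qquad
|u_2|\lesssim1/j,\qquad|\nabla u_2|\lesssim N^C;\\
|u_3|\lesssim N,\qquad\|u_3\|_{W^{1,\kappa}}\lesssim(N/\e)^C/k .
\end{gather*}
\end{lemma}

\begin{proof}
Take $R$ large enough for Proposition~\ref{pn:trans} for all the pairs $(A_l,L_l)$, and so large that these functions are supported in $\{|z|<R\}$. For each residue class $\Gamma$ of $\Z^{2m}$ modulo $2R+1$, set
\[
A_{\Gamma,l}=b\sum_{i\in\Gamma}a(\e i)A_l(\cdot-i),\qquad L_{\Gamma,l}=\sum_{i\in\Gamma}L_l(\cdot-i).
\]
Within a class, different $i$ give disjoint supports, so $\sum_{\Gamma,l}\{A_{\Gamma,l},L_{\Gamma,l}\}=-bH$. Define
\[
w_\sigma=\prod_{\Gamma,l}\big[\phi_{A_{\Gamma,l}}^\sigma,\phi_{L_{\Gamma,l}}^\sigma\big],\qquad
e_\sigma=w_\sigma^{-1}\circ\phi_H^{-b\sigma^2}.
\]
The number $J$ of factors is fixed, and $e_\sigma=\id+O(\sigma^3)$.

The compactly supported Hamiltonian of the path $e_\sigma$ is a sum of boundedly many of the functions $\pm A_{\Gamma,l}$, $\pm L_{\Gamma,l}$ and $-2b\sigma H$, composed with products of their flows. So its derivatives in $(\sigma,z)$ are bounded uniformly in $\e$, for $0\le\sigma\le1$. Its first two Taylor coefficients at $\sigma=0$ have compact support and zero Hamiltonian vector field, and hence vanish. The Hamiltonian is therefore $O(\sigma^2)$. It follows that the suspension \eqref{eq:susp} of $t\mapsto e_{\rho(t)/j}$ is a transition to $e_{1/j}$, with bounded derivatives and with drift $O(j^{-3})$.

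For each $(\Gamma,l)$, apply Proposition~\ref{pn:trans} around every $i\in\Gamma$, with $\alpha=b\,a(\e i)/j$ and $\beta=1/j$. These transitions have disjoint supports. Their product is a transition to the corresponding factor of $w_{1/j}$.

Now place the $J+1$ transitions in consecutive slabs. Compose each one on the left with $\id\times w$, where $w$ is the product of the preceding end maps. This does not change the drifts. We obtain a transition to $w_{1/j}\circ e_{1/j}=\phi_H^{-b/j^2}$ on $[0,\ell]$, where $\ell=2R(J+1)$.

Finally, conjugate by the symplectic map $(\theta,t,z)\mapsto(N\theta,t/N,z)$. The slab becomes $[0,j^{-2}]$, and the period becomes $N/k$, of which $1$ is a multiple. Drifts are multiplied by $N$, and derivative bounds change by powers of $N$. Let $u_1$ collect the terms $u'$, let $u_2$ be the drift of the suspension, and let $u_3$ collect the $O(\e^{-2m})$ terms $u''$. The stated bounds follow from \eqref{eq:trans}.
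\end{proof}

Let $t_q=q/j^2$ for $q\in\Z$. The time-one map of $(\hat\tau(t)-\hat\tau(t_q))H(z)$ is
\[
W_q(\theta,t,z)=\Big(\theta+\hat\tau'(t)H(z),\ t,\ \phi_H^{\hat\tau(t)-\hat\tau(t_q)}(z)\Big).
\]
Let $K_q$ be the transition of Lemma~\ref{lem:slab} with $b=j^2(\hat\tau(t_{q+1})-\hat\tau(t_q))$, translated to $[t_q,t_{q+1}]$. If $b=0$, take $K_q=\id$. Near $t=t_q$ we have $K_q\circ W_q=W_q$, and near $t=t_{q+1}$ we have $K_q\circ W_q=W_{q+1}$. So the maps $K_q\circ W_q$, restricted to their slabs, glue to a symplectomorphism $\Theta$.

The mean is restored by the time-one map of $\hat\tau H_0$,
\[
\Theta_0(\theta,t,z)=\big(\theta+\hat\tau'(t)H_0(z),\ t,\ z'\big),\qquad z'=\phi_{H_0}^{\hat\tau(t)}(z).
\]
Since $H_0$ is a sum of radial functions with disjoint supports, its flow rotates concentric spheres. Hence $|z'-z|\le1$ and $|D\Theta_0|\lesssim\e^{-2}$.

The map $\Theta\circ\Theta_0$ moves $(t,z)$ a bounded distance. Since $H_0(z)=H_0(z')$, its $\theta$-component on the $q$th slab is
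\begin{equation}\label{eq:theta}
\theta+\hat\tau'(t)(H_0+H)(z')+(u_1+u_2+u_3)\circ W_q\circ\Theta_0 .
\end{equation}
By \eqref{eq:split}, the middle term is $\tau'(\e^2t)a(\e z)+O(\e)$.

We can now prove Theorem~\ref{thm:large}. The dilation $D_\e(\theta,t,z)=(\theta,\e^2t,\e z)$ multiplies $\omega$ by a constant, so
\[
\Psi_\e=D_\e\circ\Theta\circ\Theta_0\circ D_\e^{-1}
\]
is symplectic. It has the required support and periodicity. Write $\Psi_\e-\Phi=v_1+v_2+v_3$, where $v_2$ and $v_3$ come from $u_2$ and $u_3$ in \eqref{eq:theta}, and $v_1$ contains all the other terms. Only $O(j^2\e^{-2})$ slabs contribute. The maps $W_q\circ\Theta_0$ preserve volume and have derivatives $O(\e^{-2})$. After increasing $C$, we therefore have
\begin{align*}
\|v_1\|_{L^\infty}&\lesssim\e+N/k,&\|v_1\|_{W^{1,\kappa}}&\lesssim(k/\e)^C,\\
\|v_2\|_{L^\infty}&\lesssim1/j,&\|v_2\|_{W^{1,\kappa}}&\lesssim(N/\e)^C,\\
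\|v_3\|_{L^\infty}&\lesssim N,&\|v_3\|_{W^{1,\kappa}}&\lesssim(N/\e)^C/k .
\end{align*}
Fix this $C$, and set $c_1=4C\kappa+2$ and $c_2=2c_1+2C\kappa+1$. These numbers do not depend on $p$. For $p\ge\max\{2c_1,2\kappa\}$, choose
\[
j=\lceil\e^{-c_1/p}\rceil,\qquad k=N\lceil\e^{-c_2}\rceil .
\]
Then $N\lesssim\e^{-2c_1/p}\le\e^{-1}$ and $N/k\le\e$. The interpolation inequality \eqref{eq:GN} gives
\begin{align*}
\|v_1\|_{s,p}^p&\lesssim\e^{\,p-\kappa-C\kappa(c_2+2)},\\
\|v_2\|_{s,p}^p&\lesssim\e^{\,c_1/2-2C\kappa}=\e,\\
\|v_3\|_{s,p}^p&\lesssim\e^{\,c_2-2c_1-2C\kappa}=\e .
\end{align*}
If also $p>\kappa+C\kappa(c_2+2)$, all three norms tend to zero. This proves Theorem~\ref{thm:large}, and with it Theorem~\ref{thm:main}. \qed

\end{document}
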